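\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Vol}{{\rm Vol}}

\title{Dehn filling along the shortest slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Filling a cusp of a hyperbolic three-manifold along its shortest slope lowers the volume by at least $2v_3=2.029\ldots$, and this is sharp. With four or more cusps the loss exceeds the volume $v_8$ of the regular ideal octahedron. Agol conjectured that the least volume of an $n$-cusped manifold, divided by $n$, tends to $v_8$. We show that the limit exists, and we reduce the conjecture to manifolds whose shortest fillings are all exceptional.
\end{abstract}

\maketitle

\section*{Introduction}
All three-manifolds in this paper are orientable. Let $N$ be a compact one, whose boundary is a possibly empty union of tori. We call it \emph{hyperbolic} when its interior carries a complete hyperbolic metric of finite volume. In general $\Vol(N)$ denotes the total volume of the hyperbolic pieces in the prime and JSJ decompositions of $N$. The Dehn filling of a hyperbolic manifold $M$ along a slope $s$ is written $M(s)$, and is \emph{exceptional} when it is not hyperbolic. The regular ideal tetrahedron and octahedron have volumes $v_3=1.01494\ldots$ and $v_8=3.66386\ldots$

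Our aim is to bound the loss $\Vol(M)-\Vol(M(s))$ from below when $s$ is short. The main result is Theorem \ref{main:teo}. It gives the optimal universal bound for the shortest slope of a cusp, and a bound larger than $v_8$ when $M$ has at least four cusps.

\subsection*{The smallest manifolds}
Martelli \cite{Ma} classified the exceptional fillings of a sequence $M_1,\ldots,M_7$ of link complements, ending with the minimally twisted chain links with five, six and seven components. These manifolds have very many exceptional fillings, and $M_n$ is expected to realize the least volume $\mu_n$ of a hyperbolic manifold with $n$ cusps. This was established for $n=1,2,4$ by Cao -- Meyerhoff \cite{CM}, Agol \cite{Ag1} and Yoshida \cite{Yo}. In particular $\mu_4=2v_8$.

For large $n$, Adams \cite{Ad} proved that $\mu_n\geq nv_3$, and the cyclic covers of the Whitehead link complement give $\mu_n\leq (n-1)v_8$. These covers are expected to be minimal when $n\geq 11$, see \cite{KPR, Yo}. Agol \cite{Ag1} conjectured that
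$$\lim_{n\to\infty}\mu_n/n=v_8.$$

We do not prove this conjecture in full. We prove that the limit exists, and that the conjectured lower bound holds for every manifold that contains no essential surface of genus zero or one with boundary. What remains open is the case in which every shortest slope of every cusp is exceptional. We also show that the smallest manifolds are of this last kind for infinitely many $n$. This gives a reason why small volume and exceptional fillings occur together in \cite{Ma}.

\subsection*{Volume and Dehn filling}
Thurston \cite{Th} showed that filling lowers the volume. Neumann and Zagier \cite{NZ} showed that the loss is asymptotic to $\pi^2A/\ell^2$, for a slope of large length $\ell$ on a cusp torus of area $A$. Hodgson and Kerckhoff \cite{HK} made this effective when $\ell/\sqrt A$ exceeds about $7.5$, and Futer, Kalfagianni and Purcell \cite{FKP} bounded the loss from above when $\ell>2\pi$. See also the recent linear bounds of Viaggi \cite{Vi}. A shortest slope has $\ell/\sqrt A<1.08$, far outside the range of \cite{HK, NZ}, and its filling is often not hyperbolic.

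\section{Main results}

\subsection{The general strategy}
By Perelman's work, a metric of scalar curvature $R\geq -6$ on a closed manifold $N$ has volume at least $\Vol(N)$. Agol, Dunfield, Storm and Thurston \cite{AST} applied this to metrics obtained by cutting and pasting, and in particular to the drilling of a geodesic. We follow their idea in the direction of filling.

We remove a horocusp from $M$ and glue in a \emph{flat} solid torus. When the slope is short, positive scalar curvature concentrates on the gluing torus. The new point is that, after a conformal change, this curvature cancels the volume of a collar lying \emph{outside} the horocusp. The collar is the one provided by B\"or\"oczky's packing bound \cite{Bo}, and it is exactly what is needed to pass the threshold $v_8$.

\subsection{The shortest slope}
A slope is \emph{shortest} if it has least Euclidean length among the slopes of its cusp. The \emph{maximal horocusp} of a cusp is obtained by expanding that cusp until it touches itself, ignoring the others. The \emph{area} of a horocusp is that of its boundary, and equals twice its volume.

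\begin{teo} \label{area:teo}
Let $s$ be a shortest slope on a cusp of a hyperbolic manifold $M$, whose maximal horocusp has area $A$. Then
$$\Vol(M)-\Vol(M(s))\ \geq\ \frac{v_3}{\sqrt3}\,\min\{A,2\pi\}.$$
\end{teo}

Without the term $\Vol(M(s))$ this follows from the classical inequality of B\"or\"oczky and Meyerhoff \cite{Me}. Set
$$\delta=\frac{2\pi v_3}{\sqrt3}=3.68180\ldots>v_8.$$

\begin{teo} \label{main:teo}
Let $s$ be a shortest slope on any cusp of a hyperbolic manifold $M$.
\begin{enumerate}
\item We have $\Vol(M)-\Vol(M(s))\geq 2v_3$. Equality holds precisely for the figure-eight knot complement and its sister.
\item If $b_1(M)\geq4$, and in particular if $M$ has at least four cusps, then
$$\Vol(M)-\Vol(M(s))\geq\delta>v_8.$$
\end{enumerate}
\end{teo}
\begin{proof}
Gabai, Haraway, Meyerhoff, N.~Thurston and Yarmola \cite{GHMTY} proved that a maximal horocusp has $A\geq2\sqrt3$, with equality only in the two manifolds named in (1). Both have volume $2v_3$, so (1) follows from Theorem \ref{area:teo}.

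Agol \cite[Section 3]{Ag2}, building on \cite{ACS}, proved that if $A<2\pi$ then some finite-index subgroup of $\pi_1(M)$ is generated by three elements. This forces $b_1(M)\leq3$. Hence $A\geq 2\pi$ in case (2), and Theorem \ref{area:teo} applies again.
\end{proof}

Longer slopes may lose less. For instance $M_4$ is a filling of $M_5$, and their volumes differ by $2.82\ldots$, see \cite{Ma}.

\subsection{The other slopes}
A simpler form of the argument gives a bound with no restriction on the slopes. It matches the asymptotics of Neumann and Zagier as the lengths go to infinity.

\begin{teo} \label{all:teo}
Let $s_1,\ldots,s_k$ be slopes of lengths $\ell_1,\ldots,\ell_k$ on disjoint embedded horocusps of $M$, of areas $A_1,\ldots,A_k$. Then
$$\Vol(M)-\Vol(M(s_1,\ldots,s_k))\ \geq\ \sum_{i=1}^k\frac{A_i}2\left(1-\frac{\ell_i}{\sqrt{\ell_i^2+4\pi^2}}\right).$$
\end{teo}

\subsection{The limit}
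The same comparison principle settles the existence part of Agol's conjecture.

\begin{teo} \label{limit:teo}
The limit $L=\lim\mu_n/n$ exists. Moreover, there is a constant $C$ such that $\mu_n\geq Ln-C$ for all $n$.
\end{teo}

Of course $L\leq v_8$. Theorems \ref{area:teo}, \ref{all:teo} and \ref{limit:teo} are proved in Section \ref{proofs:section}.

\section{The exceptional fillings}

\subsection{Terminal manifolds}
We say that a cusped hyperbolic manifold is \emph{terminal} if $M(s)$ is exceptional for every shortest slope $s$ on every cusp.

\begin{cor} \label{terminal:cor}
Every hyperbolic $M$ with $n\geq4$ cusps has a hyperbolic filling $N$ (possibly $M$ itself) with $k\geq4$ cusps, such that $N$ is terminal or $k=4$, and
$$\Vol(M)\geq\Vol(N)+(n-k)\delta.$$
Consequently, $L=v_8$ if and only if there is a constant $c$ such that every terminal manifold with $k$ cusps has volume at least $kv_8-c$.
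\end{cor}
\begin{proof}
As long as the manifold has more than four cusps and is not terminal, perform a hyperbolic filling along a shortest slope. Each step loses at least $\delta$ by Theorem \ref{main:teo}. Since $\delta>v_8$, a bound $kv_8-c$ for terminal manifolds gives $L\geq v_8$. The converse follows from Theorem \ref{limit:teo}.
\end{proof}

\subsection{Manifolds without surfaces of small genus}
When no exceptional filling can stop the process, we obtain the conjectured bound.

\begin{cor}
Let $M$ be hyperbolic with $n\geq4$ cusps. If $M$ contains no essential surface of genus zero or one with non-empty boundary, then
$$\Vol(M)\geq 2v_8+(n-4)\delta\geq(n-2)v_8.$$
If moreover $n\geq209$, then $\Vol(M)>(n-1)v_8$.
\end{cor}
\begin{proof}
By Thurston's hyperbolization, an exceptional filling with at least four boundary tori contains an essential sphere, disc, annulus or torus. Take the first type in this list that occurs, and a surface of that type that meets the cores of the filling minimally. By the usual innermost disc argument, its intersection with $M$ is essential. It has genus at most one, and it has boundary because $M$ is hyperbolic. This is excluded by hypothesis.

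Therefore $k=4$ in Corollary \ref{terminal:cor}, and $\Vol(N)\geq2v_8$ by \cite{Yo}. The last assertion holds because $205(\delta-v_8)>v_8$.
\end{proof}

\subsection{The smallest manifolds}
In the other direction, small volume forces exceptional fillings on all the cusps.

\begin{cor}
Every hyperbolic manifold with $n\geq 4$ cusps and volume less than $\mu_{n-1}+\delta$ is terminal. In particular:
\begin{enumerate}
\item every manifold with five cusps and volume at most $11$ is terminal;
\item the integers $n$ for which all the $n$-cusped manifolds of least volume are terminal have lower density at least $1-L/\delta>0$.
\end{enumerate}
\end{cor}
\begin{proof}
A hyperbolic filling along a shortest slope would have $n-1$ cusps and volume less than $\mu_{n-1}$. For (1), note that $2v_8+\delta>11$. For (2), recall that $\mu_n$ is increasing by Thurston's Dehn filling theorem. Hence at most $\mu_n/\delta$ integers $k\leq n$ satisfy $\mu_k-\mu_{k-1}\geq\delta$.
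\end{proof}

Point (1) applies to $M_5$, which has volume $10.149\ldots$, and to any five-cusped manifold that could be smaller.

\section{Proofs} \label{proofs:section}

\subsection{A comparison lemma}
We use the following consequence of Perelman's work, see \cite{AST} and \cite[Section 93]{KL}.

\smallskip
\noindent (P) \emph{Every smooth metric with scalar curvature $R\geq-6$ on a closed manifold $N$ has volume at least $\Vol(N)$.}
\smallskip

Our metrics will be singular along some tori. A \emph{crease} is a flat torus $T$, with Euclidean coordinates $x_1,x_2$, that has a neighbourhood $T\times(-t_0,t_0)$ on which the metric is
$$dt^2+f(t)^2dx_1^2+h(t)^2dx_2^2.$$
Here $f$ and $h$ are positive and continuous, they are smooth on $t\leq0$ and on $t\geq0$, and $f(0)=h(0)=1$. The scalar curvature of such a metric is
\begin{equation} \label{R:eqn}
R=-2\left(\frac{f''}f+\frac{h''}h+\frac{f'h'}{fh}\right).
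\end{equation}
So the crease carries a curvature of density
$$\kappa=2\big((f'+h')(0^-)-(f'+h')(0^+)\big).$$
We write $R_-=\max\{-R,0\}$.

\begin{lemma} \label{comparison:lemma}
Let $N$ be compact, with empty or toral boundary. Give its interior a complete metric $g$ whose ends are hyperbolic cusps, and which is smooth except on a finite union $T$ of disjoint creases with $\kappa\geq0$. Let $Z$ be a relatively compact measurable set such that
\begin{equation} \label{Q:eqn}
\int_Z\big(8|\nabla u|^2+Ru^2\big)+\int_T\kappa u^2\ \geq\ 0
\end{equation}
for every smooth function $u$. Then
$$\Vol(N)\leq\int_{N\setminus Z}(R_-/6)^{3/2}.$$
\end{lemma}

The set $Z$ may be empty, and then (\ref{Q:eqn}) holds trivially.

\begin{proof}
Call $I$ the last integral. Suppose first that $N$ is closed, and set
$$F_g(u)=\int_N\big(8|\nabla u|^2+Ru^2+2u^6\big)+\int_T\kappa u^2.$$
At every point we have $Ru^2+2u^6\geq-4(R_-/6)^{3/2}$. Using this outside $Z$, together with (\ref{Q:eqn}), we get $F_g(u)\geq-4I$ for all $u$.

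We now smooth the creases. Let $\varphi_\varepsilon(t)=\varepsilon^{-1}\varphi(t/\varepsilon)$ be an even non-negative bump function of integral one, supported in $|t|<\varepsilon$. Each of $f,h$ is a multiple of $|t|$ plus a $C^{1,1}$ function. Replace $|t|$ by its convolution with $\varphi_\varepsilon$, and smooth the other summand inside $|t|<\varepsilon$, keeping its second derivative bounded. This gives smooth metrics $g_\varepsilon=g+O(\varepsilon)$, equal to $g$ outside $|t|<\varepsilon$. Inside, their scalar curvature is $\kappa\varphi_\varepsilon+O(1)$ by (\ref{R:eqn}).

Put $E(u)=\int_N(|\nabla u|^2+u^2+u^6)$. The integral of $u^2$ on $T\times\{t\}$ is $O(E(u))$, and it differs from the integral on $T$ by $O(|t|^{1/2}E(u))$. Hence
$$|F_{g_\varepsilon}(u)-F_g(u)|\leq\eta E(u),$$
where $\eta\to0$ as $\varepsilon\to0$. Since $\kappa\geq0$ and $R$ is bounded, we also have $E\leq F_g+c$ for some constant $c$. So for small $\varepsilon$ and all $u$,
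\begin{equation} \label{F:eqn}
F_{g_\varepsilon}(u)\geq-4(1-\eta)I-\eta c.
\end{equation}

If $g_\varepsilon$ is conformal to a metric with $R\geq0$, then rescaling that metric and applying (P) gives $\Vol(N)=0$, and we are done. Otherwise, by the negative case of the Yamabe problem \cite{LP}, some metric $u^4g_\varepsilon$ has $R=-6$. This means that $-8\Delta u+Ru=-6u^5$ with respect to $g_\varepsilon$. Therefore
$$F_{g_\varepsilon}(u)=-4\int_Nu^6\leq-4\Vol(N)$$
by (P). We combine this with (\ref{F:eqn}) and let $\varepsilon\to0$.

Suppose now that $N$ has boundary. Fix a smooth positive function $\theta$ with $\theta(t)=e^{-t}$ for $t\leq0$, which is constant for $t\geq1$. On each end, replace the metric $dt^2+e^{-2t}g_0$ by $dt^2+e^{-2D}\theta(t-D)^2g_0$, with $D$ large, and cut at $t=D+2$. The modified region misses $Z$, its scalar curvature is bounded independently of $D$, and its volume is $O(e^{-2D})$. The double of $N$ has $\Vol=2\Vol(N)$, so the closed case gives $2\Vol(N)\leq2I+O(e^{-2D})$. We conclude by letting $D\to\infty$.
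\end{proof}

\subsection{Proof of Theorem \ref{all:teo}}
By continuity we may suppose that the closed horocusps are embedded and disjoint. Consider one of them, with boundary $T$ of area $A$ and a slope of length $\ell$ parallel to the $x_1$-axis. Let $t$ be the distance from the horocusp, so that $f=h=e^t$ for small $t\geq0$.

Define $r$ by $2\pi\sinh r=\ell$, and replace the horocusp by the hyperbolic tube
$$f=\frac{\sinh(r+t)}{\sinh r},\qquad h=\frac{\cosh(r+t)}{\cosh r},\qquad -r\leq t\leq0.$$
This is a smooth solid torus whose meridian is the given slope. Its volume is $\frac A2\tanh r$, where $\tanh r=\ell/\sqrt{\ell^2+4\pi^2}$. The crease has $\kappa=2(\coth r+\tanh r-2)>0$. We do this on each horocusp and apply Lemma \ref{comparison:lemma} with $Z=\emptyset$. \qed

\subsection{The collar of a horocusp}
Consider an embedded closed horocusp of $M$, with boundary $T$. We denote by $(x,t)$ the point at distance $t$ along the normal geodesic that leaves the horocusp at $x\in T$. The volume form is $e^{2t}dx\,dt$. Set
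$$m=\frac{v_3}{\sqrt3}-\frac12=0.08597\ldots$$
We need B\"or\"oczky's bound \cite{Bo} in a form that controls the depth of the collar. The proof is the classical one of Rogers and B\"or\"oczky.

\begin{lemma} \label{collar:lemma}
There is a continuous function $d\geq0$ on $T$ such that the collar $\{0\leq t<d(x)\}$ embeds in $M$, it meets the horocusp only in $T$, and
$$v(x)=\int_0^{d(x)}e^{2t}dt$$
satisfies $v\leq\frac14$ and has mean value $m$.
\end{lemma}
\begin{proof}
In the upper half-space $\{(x,y): y>0\}$, let $\{y\geq1\}$ be a lift of the horocusp. The other lifts are balls with base points $c_j$ and diameters $1-a_j<1$. They are disjoint, so
\begin{equation} \label{dist:eqn}
|c_i-c_j|^2\geq(1-a_i)(1-a_j)\geq1-a_i-a_j.
\end{equation}
Define
$$p_j(x)=a_j+|x-c_j|^2,\qquad z(x)=\min\Big\{\frac13,\ \inf_jp_j(x)\Big\}.$$
Only the indices with $a_j<\frac13$ matter, and their base points form a discrete set. A point is closer to $\{y\geq1\}$ than to the $j$-th ball exactly when $y^2>1-p_j(x)$. So the region $y^2>1-z(x)$, modulo the cusp group, embeds in $M$. Its volume is $\int_TG(z)$, where $G(z)=\frac1{2(1-z)}\leq\frac34$.

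It suffices to prove that $G(z)$ has mean at least $v_3/\sqrt3$. Indeed, we can then take $v=\lambda\,(G(z)-\frac12)$ for a suitable constant $\lambda\leq1$.

Suppose that $k$ of the functions $p_j$ take the same value $p$ at $x$. The corresponding vectors $c_j-x$ have squared norms at most $p$. By (\ref{dist:eqn}) their scalar products are at most $p-\frac12$. Squaring their sum we get
$$0\leq kp+k(k-1)\big(p-\tfrac12\big).$$
Thus $p\geq\frac14$ if $k=2$, and $p\geq\frac13$ if $k=3$. From (\ref{dist:eqn}) we also get $p_i(c_j)\geq1-a_j>p_j(c_j)$ when $i\neq j$.

The set where $z=p_j<\frac13$ is therefore the open disc $\{p_j<\frac13\}$, with some caps removed along disjoint chords, and it contains the centre $c_j$. We divide it into circular sectors and right triangles. Each triangle has as vertices $c_j$, the midpoint of a chord, and an endpoint of that chord. We estimate the mean of $G(z)$ on each piece of $T$.

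Where $z=\frac13$ we have $G=\frac34$. On a sector, $z$ is uniformly distributed on $[a_j,\frac13]$, so the mean of $G$ is at least $\frac32\log\frac32>0.6>v_3/\sqrt3$.

On a triangle, let $z_1\geq\frac14$ be the value of $z$ at the midpoint of the chord. In affine coordinates $0\leq\beta\leq\alpha\leq1$ we have
$$z=a_j(1-\alpha^2)+z_1(\alpha^2-\beta^2)+\tfrac13\beta^2.$$
The mean of $G$ is thus least when $a_j=0$ and $z_1=\frac14$. In that case the triangle has area $\sqrt3/24$, and the region above it is one of the $24$ pieces in the barycentric subdivision of a regular ideal tetrahedron. The mean is then $v_3/\sqrt3$.
\end{proof}

\subsection{Proof of Theorem \ref{area:teo}}
We take an embedded closed horocusp, and now denote its area by $A$. By continuity it suffices to prove that, if $A\leq2\pi$, the loss of volume is at least $v_3A/\sqrt3$. The shortest slope $s$ has length $\ell$ with
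$$\ell^2\leq\frac{2A}{\sqrt3}\leq\frac{4\pi}{\sqrt3},\qquad\text{hence}\qquad \ell<2.6936.$$

Choose coordinates on the boundary $T$ of the horocusp so that $s$ is parallel to the $x_1$-axis, and set $\rho=\ell/2\pi$. Replace the horocusp by the flat solid torus $S$ with metric
$$dr^2+(r/\rho)^2dx_1^2+dx_2^2,\qquad0\leq r\leq\rho.$$
We obtain a metric on $M(s)$, with a crease along $T$ where
$$\kappa=2\left(\frac{2\pi}\ell-2\right)>0.665.$$
Let $Z$ be the union of $S$ and the collar of Lemma \ref{collar:lemma}. Its complement has $R=-6$ and volume
$$\Vol(M)-\frac A2-mA=\Vol(M)-\frac{v_3}{\sqrt3}A.$$
So the theorem follows from Lemma \ref{comparison:lemma} once we verify (\ref{Q:eqn}). We do this in three steps.

\smallskip
\emph{The collar.} Fix $x\in T$ and regard $u$ as a function of $t\in[0,d]$, where $d=d(x)$. The Cauchy -- Schwarz inequality gives
$$(u(t)-u(0))^2\leq\frac{1-e^{-2t}}2\,J,\qquad J=\int_0^du'(\tau)^2e^{2\tau}d\tau.$$
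Hence
$$\int_0^d(u(t)-u(0))^2e^{2t}dt\leq\frac{v-d}2\,J\leq0.024\,J.$$
The last inequality holds because $v-d=v-\frac12\log(1+2v)$ increases with $v$, and $v\leq\frac14$. Now
$$u(t)^2\leq\tfrac{51}{50}u(0)^2+51(u(t)-u(0))^2,$$
and $6\cdot51\cdot0.024<8$. Therefore
$$\int_0^d(8u'^2-6u^2)e^{2t}dt\ \geq\ -W(x)\,u(0)^2,\qquad W=6.12\,v.$$
It remains to prove that
\begin{equation} \label{S:eqn}
8\int_S|\nabla u|^2+\int_T(\kappa-W)u^2\geq0.
\end{equation}
We have $0\leq W\leq1.53$, so this is clear if $\kappa\geq1.53$. We suppose from now on that $\kappa<1.53$. Then $\ell>2.27$ and $0.36<\rho<0.43$.

\smallskip
\emph{The solid torus.} Write $u|_T=a+w$, where $a$ is constant and $w$ has mean zero. We claim that
\begin{equation} \label{gap:eqn}
\int_S|\nabla u|^2\geq0.72\int_Tw^2.
\end{equation}
Expand $u$ in the characters of $T$. Both sides split as sums over the modes, which have the form $\phi(r)e^{i(px_1/\rho+qx_2)}$ with $p\in\mathbb Z$. We may take $\phi$ real. The energy of a mode, divided by $A$, is
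$$\frac1\rho\int_0^\rho\left(\phi'^2+\Big(\frac{p^2}{r^2}+q^2\Big)\phi^2\right)r\,dr.$$
If $p\neq0$, then $\phi(0)=0$ and the integrand is at least $(\phi^2)'$. So the expression is at least $\phi(\rho)^2/\rho$.

If $p=0$ and $q\neq0$, then $q$ is a multiple of $2\pi\ell/A\geq\ell$, and hence $q^2>5>4+4\rho^2$. The integrand is at least
$$r\big(\phi'^2+(4+4r^2)\phi^2\big)=r(\phi'-2r\phi)^2+(2r^2\phi^2)'.$$
So the expression is at least $2\rho\,\phi(\rho)^2$. Both $1/\rho$ and $2\rho$ exceed $0.72$, and (\ref{gap:eqn}) follows.

\smallskip
\emph{The conclusion.} Normalize the measure on $T$ to have mass one, and let $\|w\|$ be the $L^2$ norm. The mean of $W$ is $\overline W=6.12\,m\in(0.526,0.527)$. Since $0\leq W\leq1.53$, its variance is at most $\overline W(1.53-\overline W)<0.53$. By (\ref{gap:eqn}), the left-hand side of (\ref{S:eqn}), divided by $A$, is at least
$$(\kappa-\overline W)a^2-2\sqrt{0.53}\,|a|\,\|w\|+(5.76+\kappa-1.53)\|w\|^2.$$
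The first coefficient exceeds $0.138$ and the last exceeds $4.8$. Their product exceeds $0.66>0.53$, so this quadratic form is non-negative. This proves (\ref{S:eqn}), and hence the theorem. \qed

\subsection{Drilling at bounded cost}
To prove Theorem \ref{limit:teo} we build manifolds with many cusps as branched covers. The device of perturbing the metric to make a geodesic simple, and then branching along it, comes from Canary \cite{Ca}.

\begin{lemma} \label{drill:lemma}
There is a constant $C$ such that every hyperbolic $M$ with $n\geq1$ cusps and $\Vol(M)\leq nv_8$ contains a knot $K$ with the following properties:
\begin{enumerate}
\item it is trivial in $H_1(M;\mathbb Q)$;
\item it is a geodesic for some negatively curved metric on $M$ that equals the hyperbolic one outside a compact set;
\item its exterior $Y$ has $\Vol(Y)\leq\Vol(M)+C$.
\end{enumerate}
\end{lemma}
\begin{proof}
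It suffices to show that every sequence $X_j=\mathbb H^3/\Gamma_j$ of such manifolds has a subsequence for which one constant $C$ works.

Expand all the cusps of $X_j$, keeping their areas equal, until the first tangency. The common area is at most $2v_8$, so the shortest slopes have length less than $3$. Lift the tangency to the point $o$ at height one above the origin, between horoballs based at $\infty$ and $0$. Then $\Gamma_j$ contains elements
$$a_j=\begin{pmatrix}1&\alpha_j\\0&1\end{pmatrix},\qquad b_j=\begin{pmatrix}1&0\\\beta_j&1\end{pmatrix},\qquad 0<|\alpha_j|,|\beta_j|<3.$$
Shimizu's lemma gives $|\alpha_j\beta_j|\geq1$. After passing to a subsequence, $a_j$ and $b_j$ converge to parabolics $a$ and $b$, with entries $\alpha$ and $\beta$. The commutator $[a^3,b]$ has trace $2+9\alpha^2\beta^2$, of modulus at least $7$, so it is loxodromic.

No sequence of non-trivial elements of the $\Gamma_j$ tends to the identity. Indeed, by Shimizu's lemma such elements would eventually fix both $\infty$ and $0$, which is impossible. So a subsequence of the $\Gamma_j$ converges geometrically to a discrete torsion-free group $\Gamma$ that contains $a$ and $b$.

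Let $g$ be the metric of $X=\mathbb H^3/\Gamma$, and let $\gamma\subset X$ be the primitive closed geodesic covered by the axis of $[a^3,b]$. A multiple of $\gamma$ is null-homologous. Choose a compact submanifold $U\subset X$ whose interior contains $\gamma$ and such a homology. For large $j$, geometric convergence lets us identify $U$ with a submanifold of $X_j$, in such a way that the metrics $g_j$ of $X_j$ converge smoothly to $g$ on $U$.

The geodesic $\gamma$ has finitely many self-crossings, with no two strands tangent. Near each crossing, move the strands to disjoint geodesic arcs, and reconnect them away from the crossings. We obtain a knot $K$, as close to $\gamma$ as we wish. Its curvature vector is small and is supported in fixed arcs away from the crossings. Choose a small function $w$, supported near these arcs, that vanishes on $K$ and whose gradient along $K$ is the curvature vector. Then $K$ is a geodesic for $g'=e^{2w}g$, and $g'$ is negatively curved if $K$ is close enough to $\gamma$.

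Fix also a complete metric $g''$ on $X\setminus K$ that has a hyperbolic cusp at $K$, and that equals $g$ outside a small neighbourhood of $K$. Let $\chi$ be a cut-off function supported in the interior of $U$, equal to one near $K$ and wherever $g'$ or $g''$ differs from $g$.

The metrics $\chi g'+(1-\chi)g_j$ on $X_j$ are negatively curved for large $j$, and this proves (2). Property (1) holds by the choice of $U$. The metrics $\chi g''+(1-\chi)g_j$ on $X_j\setminus K$ equal $g_j$ outside $U$. On $U\setminus K$ their volume and scalar curvature are bounded independently of $j$. So Lemma \ref{comparison:lemma} with $Z=\emptyset$ gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{limit:teo}}
Let $M$ have $n$ cusps and volume $\mu_n\leq nv_8$, and take $K$ and $Y$ from Lemma \ref{drill:lemma}. A multiple of $K$ bounds a compact two-chain in the interior of $M$. Intersection with it defines a homomorphism $H_1(Y)\to\mathbb Z$ that vanishes on the cusps of $M$ and is non-zero on the meridian of $K$. We rescale it to be onto.

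The corresponding $k$-fold cyclic cover $Y_k$ extends to a cover $N_k\to M$ branched along $K$. The manifold $N_k$ is a filling of $Y_k$ and has $kn$ boundary tori.

Pull back to $N_k$ the negatively curved metric in which $K$ is a geodesic. The cone angles are multiples of $2\pi$, so this metric is locally CAT$(-c)$ for some $c>0$, see \cite{CD}, and its ends are hyperbolic cusps. Hence $N_k$ is aspherical with incompressible boundary, every $\mathbb Z^2$ in its fundamental group is peripheral, and this group is not virtually abelian. By geometrization $N_k$ is hyperbolic.

The invariant $\Vol$ is $v_3$ times the simplicial volume. So it is multiplicative under finite covers and does not increase under filling \cite{So, Th}. We deduce that
$$\mu_{kn}\leq\Vol(N_k)\leq\Vol(Y_k)=k\Vol(Y)\leq k(\mu_n+C)$$
for all $k$ and $n$. Since the sequence $\mu_n$ is increasing, this gives
$$\limsup_{i\to\infty}\frac{\mu_i}i\leq\frac{\mu_n+C}n$$
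for every $n$. Taking the lower limit in $n$ shows that $L$ exists. The same inequality then reads $\mu_n\geq Ln-C$. \qed

\end{document}
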